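\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem{stat}{Statement}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ic}{\mathop{\square}}
\begin{document}
\title{A complementably minimal space which is not prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a reflexive Banach space with an unconditional basis which is complementably minimal and has a continuum of mutually non-isomorphic complemented subspaces. This answers a question of Casazza, Kalton, Kutzarova and Masty\l o.
\end{abstract}
\maketitle

A. Pe\l czy\'nski \cite{P} proved that $c_0$ and $\ell_p$, $1\le p<\infty$, are complementably minimal, and deduced by his decomposition method that they are prime. Here an infinite dimensional Banach space $X$ is \emph{complementably minimal} if each of its infinite dimensional closed subspaces contains a copy of $X$ complemented in $X$. It is \emph{prime} if all its infinite dimensional complemented subspaces are isomorphic to $X$. The first non-classical complementably minimal space was Schlumprecht space $S$ (see \cite{S}, \cite{AS}). P. Casazza, N. Kalton, D. Kutzarova and M. Masty\l o obtained further examples by interpolation, and raised the question whether every complementably minimal space is prime \cite[Section 2]{CKKM}.

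Kutzarova \cite{K} looked for a counterexample among the complemented subspaces $(\sum\oplus\,\ell_\infty^{n_k})_S$ of $S$, and found that they are all isomorphic to $S$. G. Androulakis and Th. Schlumprecht \cite{AS} showed that every complemented basic sequence in $S$ has a subsequence spanning a copy of $S$. A counterexample has to fail the Schroeder--Bernstein property. Spaces failing that property were constructed in \cite{G} and \cite{GM2}, and a continuum of non-isomorphic spaces complemented in each other in \cite{FG}. Those constructions rest on a shortage of operators, whereas a minimal space embeds into each of its infinite dimensional subspaces. We shall see that the answer is nevertheless negative.

\begin{thm}
Over the real or the complex scalars, there is a reflexive, complementably minimal Banach space $X$ with a $1$-unconditional basis which has a continuum of mutually non-isomorphic infinite dimensional complemented subspaces.
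\end{thm}

The subspaces will be sums of ranges of finite dimensional projections $P_R$. Each $P_R$ almost commutes with a field of lines in $\mathbb C^4$, and twisting it by unit vectors chosen in these lines raises its rank by $2$. The norm of $X$ forces every operator to almost commute with the lines and, far out along the basis, with the unit vectors as well. This structure has to reappear in every subspace, and we record it by nonlinear maps. The ranks are then compared by the Borsuk--Ulam theorem.

Several ingredients are borrowed. The projections are built from those of M. Rieffel \cite{R}, and the jump in rank is a form of the known obstruction for almost commuting matrices, cf. \cite{EL}. Rapidly increasing sequences of $\ell_1$-averages come from \cite{S} and \cite{GM1}, and the $\ell_2$-sum over the weights from \cite{OS}. The coding is that of \cite{MR} and \cite{GM1}; for a coding adapted to a form of minimality see \cite{FS}. Our nonlinear maps are variants of those in the commutator estimates of \cite{JRW}.

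Apart from standard facts about bases \cite{LT} and spreading models, we shall use the following two results.

\begin{stat}[Borsuk--Ulam]\label{BU}
A continuous odd map from a finite dimensional normed space into one of smaller dimension vanishes at some nonzero point.
\end{stat}

\begin{stat}[Bartle--Graves, see \cite{M}]\label{BG}
If $Y$ is a quotient of a Banach space $Z$, with the quotient norm, then the quotient map has a continuous odd right inverse $b$ with $\|b(y)\|\le2\|y\|$.
\end{stat}

We begin with the projections. On a group $\Z_d^4\times\Z_2$ we denote by $T_u$ the translation by $u\in\Z^5$, and we identify functions with multiplication operators. Matrices on $\mathbb C^4$ carry the Euclidean operator norm.

\begin{prop}\label{proj}
There is a constant $C$ such that for every $R\in\N$ there are a group $A=\Z_d^4\times\Z_2$, nonzero projections $P_R,\hat P_R$ on the complex space $\ell_1(A)$, and a map $\zeta=(\zeta_r)_{r=1}^4$ from $A$ to the unit sphere of $\mathbb C^4$, with the following properties.

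{\rm(i)} $P_R=\sum_{u\in\Z^5}D_uT_u$ with $D_u$ real diagonal and $\|D_u\|\le C(1+|u|)^{-7}$.

{\rm(ii)} $\|\zeta\zeta^*(v+u)-\zeta\zeta^*(v)\|\le|u|/R$ for $v\in A$, $u\in\Z^5$.

{\rm(iii)} $\|\hat P_R\|\le C$ and $\|P_R\zeta_r-\zeta_r\hat P_R\|\le1/R$ for each $r$.

{\rm(iv)} $\rank\hat P_R=\rank P_R+2$.
\end{prop}

\begin{proof}
Put $\e(t)=\exp(2\pi it)$. Let $d$ be large and even, and let $e_{a,b}$, $0\le a,b<d$, be the basis of $\ell_1(\Z_d^2)$. For an integer $q$ with $\theta=q/d^2\in[1/3,2/3]$ define isometries by $\mathsf V_qe_{a,b}=\e(\theta a)e_{a,b+1}$ and
\[
\mathsf U_qe_{a,b}=e_{a+1,b}\quad(a<d-1),\qquad \mathsf U_qe_{d-1,b}=\e(-qb/d)e_{0,b}.
\]
Then $\mathsf V_q\mathsf U_q=\e(\theta)\mathsf U_q\mathsf V_q$. For a smooth $1$-periodic $f$ put $f(\mathsf U_q)=\sum\hat f(n)\mathsf U_q^n$. Conjugation by $\mathsf V_q$ replaces $f$ by $f(\cdot+\theta)$.

Fix a smooth function $\varphi$ equal to $0$ for $t\le0$ and to $\pi/2$ for $t\ge1/4$. On $[0,1)$ let $f(t)=\sin^2\varphi(t)-\sin^2\varphi(t-\theta)$ and $g(t)=\sin\varphi(t)\cos\varphi(t)$. The periodic extensions are smooth in $t$ and $\theta$, we have $\int_0^1 f=\theta$, and
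\[
g\,g(\cdot+\theta)=0,\qquad g\,(f+f(\cdot+\theta))=g,\qquad f^2+g^2+g(\cdot-\theta)^2=f.
\]
These identities show that
\[
\Pi_q=g(\mathsf U_q)\mathsf V_q+f(\mathsf U_q)+\mathsf V_q^{-1}g(\mathsf U_q)
\]
is a projection. The outer terms have trace $0$, and so has $\mathsf U_q^n$ for $0<|n|<d$. Hence the trace of $\Pi_q$ is $q+O(d^2\sum_{|n|\ge d}|\hat f(n)|)$, and $\rank\Pi_q=q$ for large $d$.

For $0\le x\le1$ and $y\in\mathbb R/\Z$ let $\psi(x,y)=(\chi|\cos\pi x|,\sin\pi x)$, where $\chi=1$ for $x\le1/2$ and $\chi=\e(-y)$ otherwise. This is a Lipschitz map into the unit sphere of $\mathbb C^2$ with $\psi(1,y)=\e(-y)\psi(0,y)$. In particular $\psi\psi^*$ is Lipschitz on the torus. Let $\Psi$ be multiplication by either coordinate of $\psi(a/d,b/d)$, and let $q=d^2/2$. Applying the operators to basis vectors, we see that $\mathsf U_q\Psi-\Psi\mathsf U_{q+1}$ and $\mathsf V_q\Psi-\Psi\mathsf V_{q+1}$ have norm $O(1/d)$. The same holds with $\overline\Psi$ and $q-1$ in place of $\Psi$ and $q+1$. Summing the Fourier series, and taking complex conjugates in the second case, we get
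\[
\|\Pi_q\Psi-\Psi\Pi_{q+1}\|+\|\overline\Pi_q\Psi-\Psi\overline\Pi_{q-1}\|=O(1/d).
\]
Let $\tau=\frac12\left(\begin{smallmatrix}1&-i\\ i&1\end{smallmatrix}\right)$, a projection of rank one with $\tau+\bar\tau$ the identity. Put
\begin{align*}
P_R&=\Pi_q\otimes\Pi_q\otimes\tau+\overline\Pi_q\otimes\overline\Pi_q\otimes\bar\tau,\\
\hat P_R&=\Pi_{q+1}\otimes\Pi_{q+1}\otimes\tau+\overline\Pi_{q-1}\otimes\overline\Pi_{q-1}\otimes\bar\tau,
\end{align*}
and $\zeta(a,b,a',b',c)=\psi(a/d,b/d)\otimes\psi(a'/d,b'/d)$. The ranks are $2q^2$ and $2q^2+2$. The matrix $P_R$ is real, and (i) follows from the rapid decay of $\hat f$ and $\hat g$. Finally, (ii) and (iii) hold when $d$ is large enough.
\end{proof}

For each $R$ fix these objects. Fix also unit vectors $\gamma(0),\dots,\gamma(L)$ in $\mathbb C^4$ with $\|\gamma(l+1)-\gamma(l)\|\le1/(2R)$ which pass through all values of $\zeta$, say $\zeta(v)=\gamma(\lambda_v)$. For $0\le j,l\le L$ put
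\[
\rho_j(l)=1+R\,\|\gamma\gamma^*(l)-\gamma\gamma^*(j)\|.
\]
Then $1\le\rho_j\le1+R$ and
\begin{equation}\label{rho}
\rho_j(l)\le2^{|l-l'|}\rho_j(l'),\qquad \rho_j(\lambda_{v+u})\le(1+|u|)\rho_j(\lambda_v).
\end{equation}

We need some notation for the definition of $X$. Let $(e_v)_{v\in\N}$ be the unit vectors of $c_{00}$. We write $Ex$ for the restriction of $x$ to $E\subset\N$, and $E<F$, $x<y$ for successive sets and vectors. All seminorms $g$ will satisfy $g(x)\le g(y)$ whenever $|x|\le|y|$. We build them by three operations:

(a) suprema of positive linear combinations;

(b) suprema of sums $\sum_ic_ig_i(E_ix)$, where $E_1<E_2<\cdots$ are arbitrary intervals, possibly empty, and the finite sequence $(c_i,g_i)$, $c_i\ge0$, runs through a prescribed family;

(c) infimal convolution, $(\ic_l g_l)(x)=\inf\{\sum_l g_l(x_l):x=\sum_l x_l\}$, of finitely many seminorms.

\noindent In (c) it suffices to take $x_l=\phi_lx$ with multipliers $\phi_l\ge0$, $\sum\phi_l=1$. An instance of (b) is the $p$-variation
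\[
V_pg(x)=\sup_{E_1<E_2<\cdots}\Big(\sum_ig(E_ix)^p\Big)^{1/p}.
\]
It is subadditive in $g$, and $g\le V_qg\le V_pg=V_qV_pg$ for $p\le q$. For $x_1<\dots<x_n$,
\begin{equation}\label{var}
V_pg\Big(\sum x_i\Big)\le2\sum g(x_i)+\Big(\sum V_pg(x_i)^p\Big)^{1/p}.
\end{equation}
Indeed, among the intervals which meet more than one of the supports, at most two meet any given support.

Call the positive integers \emph{stages}. A stage $k$ is \emph{ordinary}, \emph{coded} or \emph{marked} according as $k\equiv1,2,0\pmod3$. Assign to each marked $k$ a number $R(k)\in\N$, so that every value is taken infinitely often. Split the index set $\N$ of the basis into intervals $A_3<A_6<\cdots$, identifying $A_k$ with the group of Proposition \ref{proj} for $R(k)$, in lexicographic order. Put $A_k=\emptyset$ for the other stages. A vector \emph{lives after} $k$ if it is supported in $\bigcup_{t>k}A_t$. A finite set $F$ of marked stages is \emph{admissible} if $|F|\le\min F$. Split the ordinary stages into infinite sets $O_1,O_2,\dots$.

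Starting with $n_0=1$, $p_0=2$, choose integers $m_k,n_k$ and numbers $1<p_k<p_{k-1}$, in this order, with
\[
m_k\ge100^k(1+|A_k|)n_{k-1}^2,\qquad n_k^{1-1/p_{k-1}}\ge m_k^2,\qquad n_k^{2(1-1/p_k)}\le1+2^{-k}.
\]
Then $\sum_{t>k}1/m_t\le1/(50n_k^2)$ and, by H\"older's inequality,
\begin{equation}\label{hol}
\sum_{i=1}^{n}g(E_ix)\le(1+2^{-k})V_{p_k}g(x)\qquad(n\le n_k^2,\ E_1<\dots<E_n).
\end{equation}

We shall define a seminorm $N_k$ for each stage. In terms of these, put
\[
\|x\|_k=\Big(\sum_{t>k}N_t(x)^2\Big)^{1/2}+\sup\Big\{\sum_{t\in F}N_t(x):F\text{ admissible},\ \min F>k\Big\},
\]
\[
\|x\|_{k,v}=\sup_{t\in O_v,\ t>k}N_t(x),\qquad W_k=V_{p_k}\|\cdot\|_k,\qquad B_k=V_{p_{k-1}}\|\cdot\|_k.
\]
If $k$ is ordinary or marked, let
\[
N_k(x)=\|A_kx\|_{\ell_1}+W_k(x)/m_k.
\]
If $k$ is marked and $v\in A_k$, let also
\[
\mu_v(x)=|x(v)|+\frac{V_{p_k}\|\cdot\|_{k,v}(x)}{m_k},\qquad
\nu_k(x)=\|A_kx\|_{\ell_1}+\frac1{2m_k}\sup\sum_{i=1}^{n_k^2}\|E_ix\|_k,
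\]
the supremum being over successive intervals. Both are at most $N_k$. We call $N_k$, $B_k$, $\nu_k$ and the $\mu_v$ the \emph{basic seminorms} of the marked stage $k$. With the data belonging to $R=R(k)$, put $\varepsilon=2^{-L}$, $M=2^L|A_k|$, $c=(2^{L+2}(1+R)M)^{-1}$, and
\begin{gather*}
K=MN_k\,\square\,\varepsilon(N_k+B_k),\qquad h_\pm=K+\sum_{v\in A_k}2^{\pm\lambda_v}\mu_v,\\
g_j=\ic_{0\le l\le L}\ \rho_j(l)\,(2^{-l}h_++2^lh_-)\qquad(0\le j\le L).
\end{gather*}
The \emph{tests} of stage $k$ are the seminorms $cK$, $c(\nu_k+\mu_v)$ and $cg_j$. Since $h_\pm\le2MN_k$, every test is at most $N_k$. Note that $L,\varepsilon,M,c$ depend only on $R$.

Let $D$ be a finite set of tests of distinct stages. Let $\Sigma_D$ be the maximum of $\sum_{g\in D'}g$ over those $D'\subset D$ whose stages form an admissible set. If $t$ is an ordinary stage preceding all stages of $D$, put
\[
\Gamma_{t,D}=\frac1{m_t}V_{p_t}\Sigma_D\le N_t.
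\]
Fix an injection $\sigma$ from the finite sequences of such sets $D$, including the empty sequence, into $\N$. Here a test is identified with its name, so $\sigma$ is fixed in advance. If $k$ is coded, put
\[
N_k(x)=\frac1{2m_k}\sup\sum_{i=1}^{n_k}\Gamma_{t_i,D_i}(E_ix).
\]
The supremum is over successive intervals and over all \emph{special} sequences $(t_i,D_i)$, that is, those with $k<t_i\in O_{\sigma(D_1,\dots,D_{i-1})}$ for every $i$. By \eqref{hol}, $N_k\le W_k/m_k$ in this case.

Call $N_k$, the $\Gamma_{k,D}$ and the tests of stage $k$ its \emph{outputs}. Everything at stage $k$ is obtained by (a), (b), (c) from the coordinates in $A_k$ and the outputs of later stages. So the definition is a finite recursion: on vectors supported in $A_1\cup\dots\cup A_n$ the outputs of all stages after $n$ are zero, and we work downwards from $n$. The result does not depend on $n$. We let $X$ be the completion of $c_{00}$ under $\|\cdot\|=\|\cdot\|_0$. Clearly $(e_v)$ is a $1$-unconditional basis, and $\|x\|\ge\|A_kx\|_{\ell_1}$.

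Since $\|\cdot\|_{k-1}\le2N_k+\|\cdot\|_k$, we have
\begin{equation}\label{step}
W_{k-1}\le2V_{p_{k-1}}N_k+B_k,
\end{equation}
and $V_{p_{k-1}}N_k=V_{p_k}N_k=N_k$ unless $k$ is coded. On vectors living after $k$ this gives $W_{k-1}\le(1+2/m_k)W_k$. Hence, if $x$ lives after $t$ and $k\le t$,
\begin{equation}\label{low}
\|x\|_k\le W_k(x)\le2W_t(x),\qquad N_k(x)\le2W_t(x)/m_k.
\end{equation}
If moreover $t>k$ is ordinary, then $V_{p_t}\|\cdot\|_k(x)\le2W_t(x)\le2m_t\|x\|_k$. Finitely many coordinates only affect the constant, so
\begin{equation}\label{lowp}
V_p\|\cdot\|_k\le C_{k,p}\|\cdot\|_k\qquad(k\ge0,\ p>1).
\end{equation}
In particular, all our seminorms extend continuously to $X$.

Call a linear map $T$, defined on the span of some of the $e_v$, a \emph{block map} if the nonzero functionals $x\mapsto(Tx)(v)$ have successive finite supports. For such a map, an inequality $g\circ T\le Cg$ is preserved by the operations (a), (b), (c), with the same $C$. This is clear for (a) and (c). For (b), note that for successive intervals $E_i$ there are successive intervals $E_i'$ with $E_iT=TE_i'$.

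\begin{prop}\label{bdd}
Let $\mathcal K$ be a set of marked stages. The map equal to $P_{R(k)}$ on the span of $A_k$ for $k\in\mathcal K$, and to $0$ on the other coordinates, is a projection on $X$ bounded by an absolute constant. The same bound holds for the basic seminorms of any marked stage $k\notin\mathcal K$.
\end{prop}

\begin{proof}
Each basic seminorm of stage $k$ has the form
\begin{equation}\label{split}
g(x)=\sum_{v\in A_k}g(e_v)|x(v)|+g(x'),
\end{equation}
where $x'$ is the part of $x$ living after $k$. Sums and infimal convolutions preserve this form, so the tests have it too. For $v\in A_k$ we have $K(e_v)=\varepsilon$ and $h_\pm(e_v)=2^{\pm\lambda_v}+\varepsilon$. By \eqref{rho}, $\rho_j(\lambda_v)\le g_j(e_v)\le4\rho_j(\lambda_v)$. It follows that every output $g$ of stage $k$ satisfies $g(e_{v+u})\le4(1+|u|)g(e_v)$.

Fix $u$, and sort the points of $A_k$ according to which coordinates wrap around under translation by $u$. This writes $T_u$ as a sum of $32$ maps, each of which moves some unit vectors in an order preserving way and kills the rest. A direct sum $T$ of such maps over $k\in\mathcal K$ is a block map. By \eqref{split} and downward induction on the stage, $g\circ T\le4(1+|u|)g$ for all outputs, and for all basic seminorms on vectors living after their stage. Now multiply by the diagonal operators and sum over $u$, using Proposition \ref{proj}(i).
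\end{proof}

For $I\subset\N$ let $P_I$ be this projection for $\mathcal K=\{k:R(k)\in I\}$, and let $Y_I=P_IX$. These are the subspaces of the Theorem.

We turn to minimality. Call $w\in c_{00}$ \emph{$t$-flat} if it lives after $t$, $W_t(w)\le1$, and $N_s(w)\le t^{-2}$ for all marked $s>t$.

\begin{lem}\label{flat}
Let $t\ge1$.

{\rm(i)} If $(x_i)$ is a block sequence with $\|x_i\|_t\le1$, there is an infinite set $\Lambda$ such that $w=\frac1{3|F|}\sum_{i\in F}x_i$ is $t$-flat for all finite $F\subset\Lambda$ of large enough cardinality.

{\rm(ii)} Every block subspace contains a $t$-flat vector $w$ with $\|w\|_t\ge1/7$.
\end{lem}

\begin{proof}
(i) We may assume that $a_s=\lim_iN_s(x_i)$ exists for all $s>t$. Since $(a_s)\in\ell_2$, there is $s_0>t$ with $a_s<t^{-2}$ for $s>s_0$. For each $i$, $N_s(x_i)=0$ for large $s$. So we can pass to a subsequence, living after $s_0$, such that for each $s>s_0$ at most one $i$ has $N_s(x_i)>t^{-2}$. Then $N_s(w)\le t^{-2}$ for $s>s_0$ when $|F|\ge t^2$. By \eqref{var} and \eqref{lowp}, $W_s(w)\le1$ for $t\le s\le s_0$ when $|F|$ is large. Hence also $N_s(w)\le1/m_s\le t^{-2}$ for $t<s\le s_0$.

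(ii) For every $n\ge2$, every block subspace living after $t$ contains $z_1<\dots<z_n$ with $\|z_l\|_t\le1$ and $\|\sum z_l\|_t\ge n/2$. Otherwise sums of $n^r$ successive normalized vectors would have norm at most $(n/2)^r$, contrary to \eqref{lowp}. Take vectors $\frac1{3n}\sum z_l$ with $n$ large. By \eqref{var} and \eqref{lowp} we get a block sequence $(x_i)_{i>t}$ in the given subspace such that $x_i$ lives after $i$, $\|x_i\|_t\ge1/6$, and $W_s(x_i)\le1$ for $t\le s\le i$.

If some $x_i$ is $t$-flat, we are done. Otherwise $N_{s_i}(x_i)>t^{-2}$ for some marked $s_i>i$. Pass to a subsequence along which $s_i$ increases and which generates a spreading model for $\|\cdot\|_t$. Let $\alpha_n$ be the norm of the average of $n$ vectors of the model. The admissible sums show that $\alpha=\inf\alpha_n\ge t^{-2}$. Choose $n$ with $\alpha_n<2\alpha$. Successive far out averages of $n$ of the $x_i$, divided by $2\alpha$, have $\|\cdot\|_t\le1$. Apply (i) to them, fix a large $|F|$, and move $F$ to infinity. The $t$-flat vectors so obtained satisfy $\|w\|_t\to\alpha_{n|F|}/(6\alpha)\ge1/6$.
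\end{proof}

A \emph{$k$-average} is a vector $y=\frac{m_k}{n_k}\sum_{i=1}^{n_k}w_i$, where for some $n_k\le t_1<t_2<\cdots$ each $w_i\ne0$ is $t_i$-flat and supported in the stages up to $t_{i+1}$. Let $\omega$ be the uniform probability on the points $\min\supp w_i$. For an interval $E$, let $y_E$ be the part of the sum formed by those $w_i$ with $\supp w_i\subset E$.

A \emph{$k$-error} is a function $\delta\ge0$ on intervals such that $\sum\delta(E_i)^q\le\delta(E)^q$, $q=p_{k-1}$, for successive subintervals $E_i$ of $E$. Measures and the functions $E\mapsto V_{p_k}g(Ey)$ are $k$-errors. By Minkowski's inequality, so are positive linear combinations of $k$-errors.

\begin{lem}\label{av}
For each $k$-average $y$ there is a $k$-error $\delta$ with $\delta(\N)\le12/m_k$ such that $\delta(E)\ge1/n_k$ whenever $y_E\ne0$, and for all intervals $E$
\[
B_k(Ey)\le\delta(E),\qquad W_k(Ey-y_E)\le\delta(E),\qquad W_k(y_E)\le2m_k\omega(E).
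\]
\end{lem}

\begin{proof}
We first show that $\|\sum_{i\in G}w_i\|_k\le4|G|^{1/2}$ for every set $G$ of indices. By \eqref{low}, $N_s(w_i)\le2/m_s$ for $k<s\le t_i$, and all these terms together contribute at most $1$. The remaining nonzero terms $N_s(w_i)$ have $s\in(t_i,t_{i+1}]$. These ranges are disjoint and $\|w_i\|_{t_i}\le1$, so they contribute at most $|G|^{1/2}$ to the $\ell_2$-sum. Given an admissible $F$, let $i\in G$ be the first index whose range meets $F$. It contributes at most $1$ to the sum over $F$. Since $|F|\le t_{i+1}$, each later index $i'$ contributes at most $|F|t_{i'}^{-2}\le1/n_k$. The total is at most $|G|^{1/2}+3$, as required.

With $q=p_{k-1}\le2$, define the $k$-error
\[
\delta(E)=\frac{4m_k}{n_k}\Big[(n_k\omega(E))^{1/q}+\Big(\sum_iW_k(Ew_i)^q\Big)^{1/q}\Big].
\]
Since $W_k(w_i)\le2$, we have $\delta(\N)\le12m_kn_k^{1/q-1}\le12/m_k$ and $W_k(y_E)\le2m_k\omega(E)$. The first summand of $\delta(E)$ bounds $\|y_E\|_k$. The second bounds $W_k(Ey-y_E)$, because $E$ cuts at most two of the $w_i$. Thus $\|Ey\|_k\le\delta(E)$, and taking the $q$-variation gives $B_k(Ey)\le\delta(E)$.
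\end{proof}

If $t>1$ is ordinary and $y$ is a $t$-average, call $u=y/5$ an \emph{exact vector of weight $t$}. Then $N_t(u)\le2/5$ and $\|u\|_t\le B_t(u)\le3/m_t$. By \eqref{step}, $u$ is $(t-1)$-flat, so exact vectors with rapidly increasing weights can serve as the terms of a $k$-average. If $k<t$ and $g\le\sup\{N_s:s>k\text{ ordinary},\ s\ne t\}$, then \eqref{low} gives
\begin{equation}\label{off}
V_{p_k}g(u)\le\sum_{k<s<t}2/m_s+B_t(u)\le n_k^{-2}.
\end{equation}

By Lemma \ref{flat}(ii), every block subspace contains exact vectors of every such weight $t$ built from $w_i$ with $\|w_i\|_t\ge1/7$. By \eqref{hol} they satisfy $N_t(u)\ge1/70$. Since $\|u\|\le2$ and $m_t/n_t\to0$, no block sequence is equivalent to the basis of $\ell_1$. By \eqref{lowp}, none is equivalent to that of $c_0$. Hence $X$ is reflexive, by James' theorem.

\begin{prop}\label{min}
The space $X$ is complementably minimal.
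\end{prop}

\begin{proof}
By the usual perturbation argument it suffices to consider a block subspace. Choose in it vectors $y_1<y_2<\cdots$ as follows. For $v\in A_k$, $y_v$ is a $k$-average of exact vectors $u_i$ with weights $t_i\in O_v$ and $N_{t_i}(u_i)\ge1/70$. Choose functionals $f_i$, supported in $\supp u_i$, with $|f_i(x)|\le N_{t_i}(x)$ and $f_i(u_i)=N_{t_i}(u_i)$. Put $y_v^*=\frac1{2m_k}\sum f_i$, so that $y_v^*(y_v)\ge1/140$. Define
\[
Y\xi=\frac12\sum_v\xi(v)y_v,\qquad Qx=\sum_vy_v^*(x)e_v.
\]
It suffices to prove that $Y$ and $Q$ are bounded, since $QY$ is then an invertible diagonal operator.

Fix a marked $k$. Let $a,\xi,z,b$ be finitely supported vectors, with $a$ supported in the stages before $k$, $\xi$ in $A_k$, $z$ in $\bigcup_{v\in A_k}\supp y_v$, and $b$ to the right of this union. We claim that
\begin{align}
\|a+Qz+b\|&\le(1+2^{-k})\|a+z+b\|,\label{Q}\\
\|a+Y\xi+b\|&\le(1+2^{-k})\|a+\xi+b\|.\label{Y}
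\end{align}
Applying \eqref{Q} to the stages in increasing order, and \eqref{Y} in decreasing order, we then get $\|Q\|,\|Y\|\le\prod(1+2^{-k})$.

For \eqref{Q}, note that $a+z+b\mapsto a+Qz+b$ is a block map. It leaves the coordinates of earlier stages unchanged and does not increase the outputs of later stages. So it suffices to prove the inequality for the basic seminorms of stage $k$. For $B_k$ it is clear. By \eqref{hol}, $|y_v^*(z)|\le\mu_v(z)$ and $\sum_v|y_v^*(z)|\le N_k(z)$. Hence for $g=\mu_v$ or $g=N_k$, which satisfy $V_{p_k}g=g$,
\[
g(a+Qz+b)\le g(z)+g(b)\le(1+2^{-k})g(z+b).
\]
For $\nu_k$, take $n_k^2$ intervals, to the right of all the $y_v$ with $v\in A_k$, which compute $\nu_k(b)$. Replace the $|A_k|n_k$ which contribute least by the smallest intervals containing the supports of the exact vectors. This gives $\nu_k(z+b)\ge\|Qz\|_{\ell_1}+(1-|A_k|/n_k)\nu_k(b)$, which is enough.

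For \eqref{Y}, let $\omega_v$ be the measure belonging to $y_v$. Let $\delta_v(E)$ be the error given for $y_v$ by Lemma \ref{av}, plus $\sum_{v'\in A_k\setminus\{v\}}\mu_{v'}(Ey_v)$. This is a $k$-error, and $\delta_v(\N)\le13/m_k$ by \eqref{off}. Put
\[
\xi_E=\sum_v\omega_v(E)\xi(v)e_v,\qquad\delta_\xi=\sum_v|\xi(v)|\delta_v.
\]
Say that a seminorm $g$ has \emph{defect} $\theta$ if, for all $a,\xi,b$ and all intervals $E$,
\[
g(E(a+Y\xi+b))\le g(Ea+\xi_E+Eb)+\theta\,\delta_\xi(E).
\]
The moduli of the coordinates of earlier stages have defect $0$. By Lemma \ref{av} and \eqref{split}, every $g\le\|\cdot\|_k$ and every basic seminorm of stage $k$ has defect $1$.

Defects combine linearly under positive linear combinations. A common defect passes to suprema. It also passes to infimal convolutions, as one sees by applying the multipliers $\phi_l$ to $a,\xi,b$. By the choice of $c$, a common defect of the basic seminorms of a stage therefore passes to its tests.

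Next we show that a common defect $\theta$ is preserved by each use of (b) at a stage before $k$. In all these uses $(c_i)$ has norm at most $1$ in the dual of $\ell_{p_{k-1}}$. So for successive $E_i\subset E$ we have $\sum c_i\delta_\xi(E_i)\le\delta_\xi(E)$. It remains to see that
\begin{equation}\label{conv}
\sum_ic_ig_i(E_ia+\xi_{E_i}+E_ib)\le g(x),\qquad x=Ea+\xi_E+Eb,
\end{equation}
where $g$ is the resulting seminorm. Define a random increasing map on $\supp x$ by sending each $v\in A_k\cap\supp x$ to a point with law $\omega_v$ conditioned on $E$, and fixing the other points. The preimages $E_i'$ of the $E_i$ are successive, so $\sum c_ig_i(E_i'x)\le g(x)$. The expectation of $E_i'x$ is $E_ia+\xi_{E_i}+E_ib$, and \eqref{conv} follows by convexity.

It now follows by downward induction that $\|\cdot\|_t$ and the outputs of stage $t\le k$ have defect $3^{k-t}$. Indeed, for $t<k$ the seminorms to which stage $t$ applies (b) are $\|\cdot\|_t$, $\|\cdot\|_{t,v}$, $\Sigma_D$ and $\Gamma_{s,D}$. Each is a supremum of sums consisting of a seminorm dominated by $\|\cdot\|_k$ and of at most two outputs of each stage in $(t,k]$, with coefficients at most $1$. So each has defect $1+2\sum_{t<s\le k}3^{k-s}=3^{k-t}$. Taking $t=0$ and $E=\N$, we get
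\[
\|a+Y\xi+b\|\le\|a+\xi+b\|+13\cdot3^k\|\xi\|_{\ell_1}/m_k,
\]
which implies \eqref{Y}.
\end{proof}

The purpose of the coded stages is to make every operator respect the tests.

\begin{prop}\label{rig}
Let $U$ be an operator on $X$ and $\eta>0$. Then all but finitely many tests $g$ satisfy
\[
g(Ux)\le120\|U\|g(x)+\eta\|x\|\qquad(x\in X).
\]
\end{prop}

\begin{proof}
Suppose not, with $\|U\|=1$. There are tests $g^i$, of stages $k_1<k_2<\cdots$, and unit vectors violating the inequality. Since $g^i\le N_{k_i}$ tends to $0$ pointwise on $X$, we can subtract a weak limit of these vectors, rescale and perturb. We obtain $\alpha>0$ and block sequences $(x_i)$, $(x_i')$ with
\[
\|x_i\|\le1,\qquad\sum\|Ux_i-x_i'\|<\alpha,\qquad\sup_ig^i(x_i)<\alpha,\qquad g^i(x_i')\ge120\alpha.
\]
We may assume that $\lim_iN_s(x_i)$ exists for every $s$. These limits tend to $0$ as $s\to\infty$, and $g^l(x_i)=0$ for fixed $i$ and large $l$. So, passing to a subsequence, we may assume that $\sum_lg^l(x_i)\le\alpha$ for every $i$. For $x=\sum a_ix_i$ write $x'=\sum a_ix_i'$. Then $\|x'\|\le\|x\|+\alpha$ if all $|a_i|\le1$.

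Let $t>1$ be ordinary. Lemma \ref{flat}(i) provides an exact vector $u$ of weight $t$ whose terms have the form $w=\frac1{3|F|}\sum_{i\in F}x_i$. We take each $|F|$ large and then $F$ far out, so that $\{k_i:i\in F\}$ is admissible and lies after $t$. Let $D$ be the set of the tests $g^i$ with $x_i$ occurring in $u$. Then $\Sigma_D(w')\ge40\alpha$. Also $\Sigma_D(x_i)\le\alpha$ and $\Sigma_D\le\|\cdot\|$. So \eqref{var} and \eqref{lowp} give $V_{p_t}\Sigma_D(w)\le\alpha$ once $|F|$ exceeds a bound depending only on $t$ and $\alpha$. Using \eqref{hol}, we obtain
\begin{equation}\label{gam}
\Gamma_{t,D}(u)\le\alpha/5,\qquad\Gamma_{t,D}(u')\ge4\alpha.
\end{equation}

Now let $k$ be a large coded stage. Choose such triples $(t_i,u_i,D_i)$, $i\le n_k$, one after another, so that $(t_i,D_i)$ is special and $y=\frac{m_k}{n_k}\sum u_i$ is a $k$-average. By \eqref{gam}, $\|y'\|\ge N_k(y')\ge2\alpha$, and hence $\|y\|\ge\alpha$.

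To estimate $\|y\|$ from above, let $(s_l,D_l')$ be any special sequence. If $s_l\ne t_i$, then $\Gamma_{s_l,D_l'}(u_i)\le n_k^{-2}$ by \eqref{off}. If $s_l=t_i$, then $l=i$ and $D_j'=D_j$ for $j<i$. So there is at most one $i$ with $s_i=t_i$ and $D_i'\ne D_i$. For that $i$ we use $\Gamma_{s_i,D_i'}(u_i)\le N_{t_i}(u_i)\le1$, and for the other $i$ with $s_i=t_i$ we use \eqref{gam}. In the notation of Lemma \ref{av} this gives
\[
N_k(Ey)\le N_k(y_E)+\delta(E)\le(\alpha/10+1/n_k)\,\omega(E)+2\delta(E).
\]
Therefore $V_{p_{k-1}}N_k(y)\le\alpha/10+25/m_k$. By \eqref{low} and \eqref{step}, $\|y\|\le2W_{k-1}(y)\le2\alpha/5+124/m_k$. This is less than $\alpha$ for large $k$, a contradiction.
\end{proof}

For a marked stage $k$, with $R=R(k)$, define equivalent norms on $X$ by
\begin{gather*}
H_\pm=h_\pm+\varepsilon\|\cdot\|,\qquad J_l=2^{-l}H_++2^lH_-,\\
\tn{\cdot}=\ic_{0\le l\le L}J_l,\qquad G_j=\ic_{0\le l\le L}\rho_j(l)J_l.
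\end{gather*}

\begin{lem}\label{norms}
Let $U$ be an operator on $X$. There is $C$, depending only on $\|U\|$, such that for each $R$ and all sufficiently large marked $k$ with $R(k)=R$:

{\rm(i)} $G_j(Ux)\le CG_j(x)$ for all $j$ and all $x\in X$;

{\rm(ii)} for some $k'\ge k$, $H_\pm(Ux)\le CH_\pm(x)$ whenever $x$ lives after $k'$.
\end{lem}

\begin{proof}
Put $C_1=120\|U\|$ and $\eta=\varepsilon/(10M)$. Since $\eta$ and $c$ depend only on $R$, Proposition \ref{rig} shows that for large $k$
\begin{equation}\label{tests}
g(Ux)\le C_1g(x)+\eta\|x\|\qquad\text{for }g=K,\ \nu_k+\mu_v,\ g_j.
\end{equation}
So (i) follows once we prove that
\[
g_j+\varepsilon\rho_j(0)\|\cdot\|\le G_j\le9g_j+2\varepsilon\rho_j(0)\|\cdot\|.
\]
The first inequality holds because $2^l\rho_j(l)\ge\rho_j(0)$. For the second, let $x\in c_{00}$. Using multipliers, take a decomposition $x=\sum x_l$ optimal for $g_j$, and split $x_l=x_l'+x_l''$ so that
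\[
K(x_l)=\varepsilon(N_k+B_k)(x_l')+MN_k(x_l'').
\]
We may assume that $x_l'$ lives after $k-1$. By \eqref{low} and \eqref{step}, $\varepsilon\|x_l'\|\le4K(x_l)$, so $H_\pm(x_l')\le5h_\pm(x_l)$ and $G_j(\sum x_l')\le5g_j(x)$. For $x''=\sum x_l''$ we have
\[
J_0(x'')\le4MN_k(x'')+2\varepsilon\|x\|\le4\sum_lh_-(x_l)+2\varepsilon\|x\|.
\]
Hence $G_j(x'')\le\rho_j(0)J_0(x'')\le4g_j(x)+2\varepsilon\rho_j(0)\|x\|$.

For (ii), let $(x_i)$ be a normalized block sequence with $\mu_v(x_i)\to\alpha$ and $\mu_v(Ux_i)\to\beta$. The sequence $(Ux_i)$ is weakly null, so after passing to a subsequence it differs from a sequence of successive vectors by a norm null sequence. Let $x$ be the sum of $n=n_k^2$ far out terms $x_i$. By \eqref{hol}, $\mu_v(Ux)\ge n\beta/2-o(1)$, while $\mu_v(x)\le n\alpha+o(1)$ and $\|x\|\le n$. Also $\nu_k(x)\le n/m_k$, because $n$ successive intervals have at most $2n$ nonempty intersections with $n$ successive supports. Thus \eqref{tests} gives $\beta\le2C_1\alpha+2C_1/m_k+2\eta$.

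If $2C_1/m_k<\eta$, it follows that there is $k'$ such that
\[
\mu_v(Ux)\le2C_1\mu_v(x)+3\eta\|x\|
\]
for all $v\in A_k$ and all $x$ living after $k'$. Together with \eqref{tests} for $K$, this proves (ii).
\end{proof}

It remains to distinguish the spaces $Y_I$. The complex space $Y_I$ is the complexification of the real one, so from now on we may take the scalars to be complex.

Fix a marked stage $k$ and $R=R(k)$. The \emph{cost} of a decomposition $x=\sum_{l=0}^Lx_l$ is $\sum J_l(x_l)$. By Statement \ref{BG} there is a decomposition $x=\sum b_l(x)$ of cost at most $2\tn x$ which is continuous and odd in $x$. Put
\[
\Omega_fx=\sum_{l=0}^Lf(l)b_l(x),\qquad\Omega_r=\Omega_{\gamma_r},
\]
where $\gamma_1,\dots,\gamma_4$ are the coordinates of $\gamma$. We only use functions $f$ which are products of at most three of the $\gamma_r,\bar\gamma_r$. Thus $\tn{\Omega_fx}\le2\tn x$ and $|f(l+1)-f(l)|\le2/R$.

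The choice of the decomposition hardly matters. For any decomposition $x=\sum x_l$ of cost $\kappa$,
\begin{equation}\label{key}
\tn{\Omega_fx-\textstyle\sum_lf(l)x_l}\le18\kappa/R.
\end{equation}
To see this, let $z_l=b_l(x)-x_l$ and $s_l=\sum_{j\le l}z_j=-\sum_{j>l}z_j$. Using the first expression for $H_+$ and the second for $H_-$, we get $J_l(s_l)\le\sum_j2^{-|l-j|}J_j(z_j)$. So $\sum J_l(s_l)\le9\kappa$, and \eqref{key} follows from $\sum f(l)z_l=\sum_{l<L}(f(l)-f(l+1))s_l$.

Write $\Phi\sim\Psi$ if $\tn{\Phi x-\Psi x}\le C\tn x/R$ for all $x$. Here and below $C$ may depend on the norms in $X$ of the given operators, but not on $R$ or $k$. By \eqref{key}, $\Omega_f\Omega_{f'}\sim\Omega_{ff'}$ and
\begin{equation}\label{add}
\tn{\Omega_f(x+y)-\Omega_fx-\Omega_fy}\le36(\tn x+\tn y)/R.
\end{equation}

\begin{lem}\label{comm}
Let $U$, $k$, $k'$ be as in Lemma \ref{norms}, and let $I\subset\N$.

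{\rm(i)} $\tn{Ux}\le C\tn x$, and $U\Omega_f\sim\Omega_fU$ for $f=\gamma_r\bar\gamma_{r'}$.

{\rm(ii)} $U\Omega_r\sim\Omega_rU$ on the vectors living after $k'$.

{\rm(iii)} If $R\notin I$, then $P_I\Omega_r\sim\Omega_rP_I$. If $R\in I$, then $P_I\Omega_r\sim\Omega_r\hat P$, where $\hat P$ is obtained from $P_I$ by replacing $P_R$ with $\hat P_R$ on the single interval $A_k$. In both cases $\tn{P_Ix}\le C\tn x$.
\end{lem}

\begin{proof}
(i) Let $x_j=b_j(x)$. Since $\rho_j(j)=1$, we have $G_j(Ux_j)\le CJ_j(x_j)$. So $Ux_j=\sum_ly_{jl}$ with $\sum_{j,l}\rho_j(l)J_l(y_{jl})\le C\tn x$. The vectors $\sum_jy_{jl}$ form a decomposition of $Ux$ of cost at most $C\tn x$. By \eqref{key}, $\Omega_fUx$ is within $C\tn x/R$ of $\sum_{j,l}f(l)y_{jl}$. On the other hand $U\Omega_fx=\sum_{j,l}f(j)y_{jl}$, and $|f(l)-f(j)|\le\rho_j(l)/R$.

(ii) Restrict the $b_l(x)$ to the stages after $k'$ and apply $U$. This gives a decomposition of $Ux$ of cost at most $C\tn x$. Now use \eqref{key} for $x$ and for $Ux$, and the bound in (i).

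(iii) By \eqref{add}, we may treat separately the vectors vanishing on $A_k$ and those supported in $A_k$. On the former, $P_I$ is bounded for $H_\pm$ by Proposition \ref{bdd}, and we argue as in (ii). For the latter, $\tn x\ge\|x\|_{\ell_1}$. Also $\|e_v\|\le4$ by \eqref{low} and \eqref{step}, so $J_{\lambda_v}(e_v)\le12$. Placing the coordinate $v$ at $l=\lambda_v$ therefore gives a decomposition of cost at most $12\|x\|_{\ell_1}$. By \eqref{key}, $\Omega_r\sim\zeta_r$ on these vectors, and Proposition \ref{proj}(iii) applies.
\end{proof}

\begin{prop}\label{noniso}
If $Y_I$ is isomorphic to $Y_{I'}$, then $I$ and $I'$ differ by a finite set.
\end{prop}

\begin{proof}
Composing an isomorphism with $P_I$ and its inverse with $P_{I'}$, we get operators $U,U'$ on $X$ such that $U'U=P_I$, $P_{I'}U=U$, and $U$ maps $Y_I$ onto $Y_{I'}$. Let $R\in I\setminus I'$. By symmetry, it suffices to bound $R$ in terms of $\|U\|$ and $\|U'\|$. Choose $k$ with $R(k)=R$, and $k'$, so that Lemma \ref{norms} holds for both $U$ and $U'$. Define a continuous odd map $\Phi:X\to Y_{I'}$ by
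\[
\Phi=P_{I'}\sum_{r'=1}^4\Omega_{\bar\gamma_{r'}}U\Omega_{r'}.
\]
By \eqref{add}, Lemma \ref{comm} and the identity $\sum|\gamma_{r'}|^2=1$,
\begin{equation}\label{twist}
\Omega_r\Phi\sim P_{I'}\sum_{r'}\Omega_{\gamma_r\bar\gamma_{r'}}U\Omega_{r'}
\sim P_{I'}U\sum_{r'}\Omega_{\gamma_r|\gamma_{r'}|^2}=U\Omega_r.
\end{equation}

Let $E=A_1\cup\dots\cup A_{k'}$, and let $Z$ be the space of vectors of $Y_I$ living after $k'$. Then $U(Z)$ is a closed subspace of $Y_{I'}$ of codimension $\dim EP_IX$. By Proposition \ref{proj}(iv),
\[
\dim E\hat PX=\dim EP_IX+2.
\]
Apply Statement \ref{BU} to the map from $E\hat PX$ to $Y_{I'}/U(Z)$ induced by $\Phi$. We find $0\ne x\in E\hat PX$ and $z\in Z$ with $\Phi x=-Uz$. Put $y=x+z$. Then $\hat Py=y\ne0$, and $\tn x,\tn z\le\tn y$ since $x$ and $z$ are disjointly supported.

Let $\simeq$ denote equality up to $C\tn y/R$ in the norm $\tn\cdot$. By \eqref{add}, \eqref{twist} and Lemma \ref{comm}(ii),
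\[
U\Omega_ry\simeq U\Omega_rx+U\Omega_rz\simeq\Omega_r\Phi x+\Omega_rUz=0.
\]
Hence, by Lemma \ref{comm}(iii) and the bound for $U'$ in Lemma \ref{comm}(i),
\[
\Omega_ry=\Omega_r\hat Py\simeq P_I\Omega_ry=U'U\Omega_ry\simeq0.
\]
Finally $y\simeq\sum_r\Omega_{\bar\gamma_r}\Omega_ry\simeq0$. That is, $\tn y\le C\tn y/R$, and so $R\le C$.
\end{proof}

The space $Y_I$ is infinite dimensional when $I\ne\emptyset$, and there is a continuum of nonempty subsets of $\N$ no two of which differ by a finite set. Thus Propositions \ref{bdd}, \ref{min} and \ref{noniso} prove the Theorem.

Recall that a space is \emph{primary} if, whenever it is written as a direct sum of two subspaces, one of them is isomorphic to the whole space. The semigroup argument in the next proof is the one used for projections in \cite{Cu}.

\begin{cor}
The isomorphism classes of infinite dimensional complemented subspaces of $X$ form, under direct sum, an abelian group of cardinality continuum. Each of these spaces is complementably minimal and embeds complementably in all the others. None of them is primary, and exactly one class is isomorphic to its square. No infinite dimensional subspace of $X$ is prime.
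\end{cor}

\begin{proof}
Every infinite dimensional subspace of $X$ contains a copy of $X$, and hence of each complemented subspace of $X$, which is complemented in $X$. This gives the second and the last assertions. Splitting the basis into two infinite parts, we see that $X\oplus X$ embeds complementably in $X$. So the classes form a commutative semigroup, and for any classes $Y,Z$ there is a class $Z'$ with $Y\approx Z\oplus Z'$. Such a semigroup is a group. Its cardinality is the continuum, by the Theorem and the separability of $X$. Only the neutral element satisfies $Y\approx Y\oplus Y$. If $Z$ is neither $Y$ nor the neutral element, then neither $Z$ nor $Z'$ is isomorphic to $Y$.
\end{proof}

\noindent{\bf Remark.} The proof depends on the tests built into the norm, and says nothing about $S$ itself. Nor does it address the other question in \cite[Section 2]{CKKM}, whether complementable minimality passes to dual spaces.

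\medskip
\noindent{\bf Question.} Can a complementably minimal space which is not prime be superreflexive, or have a subsymmetric basis?

\end{document}
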